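\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,hyperref}
\usepackage[OT2,T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}
\numberwithin{equation}{section}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathrm N}
\newcommand{\ee}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\bv}{\mathbf v}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\newcommand{\cT}{\mathcal T}
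\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Distribution of $p$-class groups]{Distribution of $p$-class groups of $p$-extensions of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the distribution of the $p$-part of the class group, modulo genus theory, for tame extensions of a number field $k$ whose Galois group is an arbitrary finite $p$-group $G$. Here $p$ is any prime dividing neither the class number nor the number of roots of unity of $k$. The $p$-class number is an explicit higher genus number times a factor with a limiting distribution. This distribution is of Cohen--Lenstra type over a canonical order containing $\Z_p[G]$, which need not be maximal.
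\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a number field and $G$ a finite group. For primes $p\nmid |G|$, the distribution of the $p$-part of the class group of a $G$-extension of $k$ is the subject of the heuristics of Cohen, Lenstra and Martinet \cite{CL84,CM90}. When $p$ divides $|G|$, genus theory gets in the way: Frei, Loughran and Newton \cite{FLN23} showed that the genus number of an abelian extension has unbounded average and takes each value with density zero. For $G=\Z/p\Z$, Gerth \cite{Ger87} conjectured that a Cohen--Lenstra law reappears once the genus group is removed, and this is now a theorem of Smith \cite[Thm.~1.12]{SmiI}; see also \cite{KP22}.

For larger groups, ramification forces much more than the genus group. Liu \cite{Liu24} has made a conjecture for abelian $G$, and Koymans and Liu \cite{KL25} have given a formula for the ranks of the forced part for $100\%$ of abelian $p$-extensions. We know of no limit law in the literature for a $p$-group of order greater than $p$, and of no prediction for non-abelian $p$-groups. In this paper we find and prove such a law for all $p$-groups of odd order.

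Throughout, $G$ is a non-trivial finite $p$-group and we assume that
\[
 p\nmid h(k),\qquad \mu_p\not\subset k.
\]
For $k=\Q$ this allows every odd prime. Let $u$ be the rank of $\mathcal O_k^\times$. A \emph{$G$-extension} is a continuous surjection $G_k\to G$ which is unramified above $p$, and $K$ denotes the field that it cuts out. We order $G$-extensions by the norm $\Phi(K)$ of the product of the ramified primes, and all densities refer to this ordering. We write $h_p(K)=|\Cl(K)[p^\infty]|$.

A \emph{lattice} is a $\Z_p[G]$-module $T$ which is free of finite rank over $\Z_p$. Its product of Tamagawa numbers is
\[
 c_K(T)=\prod_{v} |H^1(I_v,T)^{D_v}|,
\]
where $I_v\subset D_v\subset G$ are the inertia and decomposition groups at the prime $v$. Call $T$ \emph{optimal} if it maximises $c_K$ among the lattices spanning $T\otimes\Q_p$.

\begin{definition}
The \emph{genus order} $\Lambda_K$ is the smallest optimal lattice in $\Q_p[G]$ containing $1$. The \emph{higher genus number} of $K$ is
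\begin{equation}\label{eq:genus}
 \fg^*_K=\frac{c_K(\Lambda_K)}{[Z^1(G,\Lambda_K):Z^1(G,\Z_p[G])]\,[\Lambda_K:\Z_p[G]]^{u}}.
\end{equation}
\end{definition}

We show in Lemma \ref{lem:order} that $\Lambda_K$ exists and is a ring. Both invariants depend only on the inertia and decomposition groups of the ramified primes.

For a lattice $T$ spanning $V$, let $\Sha_K(T)\subset H^1(k,V/T)$ be the group of classes which lie in the image of $H^1_{\mathrm{ur}}(k_v,V)$ at every prime $v$. This is the Tate--Shafarevich group of Bloch and Kato \cite{BK90}. By Shapiro's lemma, $\Sha_K(\Z_p[G])$ is dual to $\Cl(K)[p^\infty]$.

\begin{theorem}\label{thm:number}
For $100\%$ of $G$-extensions, the dual of $\Sha_K(\Lambda_K)$ is a submodule of $\Cl(K)[p^\infty]$ of index $\fg_K^*$, and the quotient is killed by $|G|$. For each $n\geq0$ the $G$-extensions with
\[
 h_p(K)=p^n\,\fg^*_K
\]
have a density, and these densities sum to $1$.
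\end{theorem}

The densities are given by our main theorem, which also describes the module structure. For an order $\Lambda$ in $\Q_p[G]$, let $\Lambda'$ be its image in $\Q_p[G]/(\sum_{g}g)$. In \S\ref{sec:Y} we attach to $100\%$ of $G$-extensions a module $Y_K$ over $\Lambda'=\Lambda_K'$. It sits in an exact sequence
\[
 \Lambda'\otimes_{\Z[G]}\Cl(K)\to Y_K\to Y_0\to0,
\]
where $Y_0$ depends only on $k$, $G$ and $\Lambda_K$. It satisfies $\Sha_K(T)=\Ext^1_{\Lambda'}(Y_K,T)$ for every $\Lambda'$-lattice $T$, and $\Sha_K(\Lambda_K)=\Ext^1_{\Lambda'}(Y_K,\Lambda')$.

\begin{theorem}\label{thm:main}
Only finitely many orders $\Lambda$ occur as genus orders, and the $G$-extensions with $\Lambda_K=\Lambda$ have a density $\delta_\Lambda$. Suppose that $\delta_\Lambda>0$, and let $Y\to Y_0$ be a surjection of $\Lambda'$-modules with finite kernel $X$. Then the $G$-extensions with $\Lambda_K=\Lambda$ and $Y_K\cong Y$ over $Y_0$ have density $\delta_\Lambda\,\mu(Y)$, where
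\[
 \mu(Y)=\frac{1}{|X|^{u}\,|\Aut_{Y_0}(Y)|}\prod_{S}\prod_{i\geq1}
 \left(1-\frac{|\Ext^1_{\Lambda'}(Y,S)|}{|\Hom_{\Lambda'}(Y,S)|\,|S|^{u}\,|\End_{\Lambda'} S|^{i}}\right)
\]
and $S$ runs over the simple $\Lambda'$-modules. Moreover $\sum_Y\mu(Y)=1$.
\end{theorem}

To prove this we calculate the moments of $Y_K$. They count lifts of $G_k\to G$ to larger $p$-groups with conditions at every ramified prime. We count such lifts by showing that the Frobenius elements in Koch's presentation of a tame pro-$p$ Galois group are jointly equidistributed (Theorem \ref{thm:equi}).

\begin{remark}
Suppose that $k=\Q$ and $G$ is abelian. If one replaces $\Lambda_K$ in \eqref{eq:genus} by the lattice $\Z_p[G]+\Z_p|G|^{-1}\sum_g g$, one obtains $|G|^{-1}\prod_v|I_v|$. This is Furuta's formula \cite{Fur67} for the genus number studied in \cite{FLN23}. Thus classical genus theory accounts for one lattice, and $\fg_K^*$ for the best one. That the largest Tamagawa ratio should govern the size of a Selmer group is a principle which we take from \cite{SmiII,KS26}.
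\end{remark}

\begin{example}\label{ex:intro}
The following statements are proved in \S\ref{sec:examples}.
\begin{enumerate}
\item Let $G$ be abelian. Then $\Lambda_K$ is the maximal order for $100\%$ of $K$. As $\chi$ runs over the non-trivial characters of $G$ up to Galois conjugacy, the $\Z_p[\chi]$-modules $\Sha_K(\Z_p[\chi])$ are asymptotically independent, and each is isomorphic to a given finite module $X$ with density
\[
 \frac{1}{|X|^{u+1}|\Aut X|}\prod_{i\geq u+2}(1-p^{-i}).
\]
For $G=\Z/p\Z$ this is the law of Gerth and Smith.
\item Let $k=\Q$ and $G=\Z/p^2\Z$. Suppose that $a,b,c$ ramified primes have $(|I_v|,|D_v|)=(p^2,p^2),(p,p^2),(p,p)$ respectively. Then
\[
 h_p(K)=p^{2a+b+pc-p-1}
\]
with density $\prod_{i\geq2}(1-p^{-i})^2$.
\item Let $k=\Q$ and let $G$ be the Heisenberg group of order $27$ and exponent $3$. Suppose that $\omega$ primes ramify, and that $\omega'$ of them have central decomposition group. Then
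\[
 h_3(K)=3^{6\omega+3\omega'-28}
\]
with density $\frac98\prod_{i\geq2}(1-3^{-i})^6=0.3957\ldots$. Here the genus order is not maximal. Applying the Cohen--Martinet heuristics to a maximal order would give $0.4891\ldots$ instead.
\end{enumerate}
\end{example}

Our last theorem determines the number of cyclic factors of each order in $\Cl(K)[p^\infty]$, up to an error which is bounded in probability.

\begin{theorem}\label{thm:torsion}
Fix $n\geq1$, and let $c_K^{(n)}$ be the maximum of $c_K(T)$ over the lattices $\Z_p[G]\subset T\subset p^{-n}\Z_p[G]$. Then $|\Cl(K)[p^n]|/c_K^{(n)}$ is bounded below by a positive constant, and has bounded mean on a set of $G$-extensions of density $1$.
\end{theorem}

\section{Equidistribution of Frobenius elements}

Subgroups of profinite groups are taken to be closed and homomorphisms to be continuous. Let $\cP$ be the set of primes $v$ of $k$ with $\N v\equiv1\bmod p$, totally ordered by increasing norm. No other prime can ramify tamely in a $p$-extension. Fix a generator $\zeta$ of $\varprojlim\mu_{p^n}(\bar k)$, and use it to view $\mu_{p^\infty}$ inside $\mathbb C^\times$. Put $\ee(x)=\exp(2\pi i x)$ for $x\in\Q_p/\Z_p$.

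For each $v\in\cP$, fix a Frobenius element of $G_{k_v}$. Choose $k$-embeddings $\iota_v:\bar k\to\bar k_v$ independently at random with respect to Haar measure. Let $y_v\in G_k$ be the resulting Frobenius element, and let $x_v\in G_k$ be an element of the inertia group with $p$-adic tame character $\iota_v(\zeta)$. The maximal pro-$p$ quotient of $G_{k_v}$ is generated by $x_v,y_v$ with the single relation $y_vx_vy_v^{-1}=x_v^{\N v}$.

Let $B$ be large and put $\ell=\log\log B$. A prime is \emph{small} if its norm is at most $\exp(\ell^{10})$. Our main counting result is as follows.

\begin{theorem}\label{thm:equi}
Fix a finite $p$-group $E$, a power $e>1$ of $p$ and $A>0$. Let $s\leq r\leq A\ell$ and let $\tau_i,\phi_i\in E$ for $1\leq i\leq r$, where the $\tau_i$ generate $E$. Let $\cV$ be the set of increasing tuples $\bv=(v_1,\dots,v_r)$ in $\cP$ such that $\prod\N v_i\leq B$, exactly $s$ of the $v_i$ are small, and each $\N v_i$ lies in a prescribed set of classes modulo $e$. Assume that $\phi_i\tau_i\phi_i^{-1}=\tau_i^{\N v_i}$ for all $i$ and all $\bv\in\cV$.

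Let $P(\bv)$ be the probability that there is a homomorphism $G_k\to E$, unramified outside $\bv$, with $x_{v_i}\mapsto\tau_i$ and $y_{v_i}\mapsto\phi_i$ for all $i$. Then there is $\delta=\delta(k,E,e,A)>0$ such that
\[
 \sum_{\bv\in\cV}P(\bv)\leq |E|^{-r+s+|E|^2}|\cV|+O(B\exp(-\delta\ell^2)).
\]
Call $g\in E$ \emph{popular} if $g=\tau_i$ for at least $|E|$ indices $i>s$. If the popular elements generate $E$, then
\[
 \sum_{\bv\in\cV}P(\bv)=|E|^{-r-u}|\cV|+O(B\exp(-\delta\ell^2)).
\]
\end{theorem}

Treating Frobenius elements as random words is the heuristic of Boston and Ellenberg \cite{BE11}, who consider a fixed number of primes. The idea of taking differences over a grid of primes until a Frobenius symbol appears is due to Smith \cite{SmiI}. We carry it out with the Cauchy--Schwarz inequality and the Magnus expansion.

In this section a quantity is \emph{negligible} if it is $O(\exp(-\delta\ell^2))$ for some $\delta>0$. It remains so after multiplication by $\exp(O(r))$.

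\subsection{Presentations}
By Kummer theory and the Chebotarev density theorem, we may fix a set $S_0\subset\cP$ of $u$ primes such that $\mathcal O_k^\times\otimes\F_p\to\prod_{v\in S_0}\F_v^\times\otimes\F_p$ is an isomorphism. We take $B$ so large that these primes are small. Let $\Omega$ be the set of primes in $\cP$ of norm at most $B$. For $S_0\subset S\subset\Omega$, let $k_S$ be the maximal pro-$p$ extension of $k$ unramified outside $S$, and let $\Gamma_S=\Gal(k_S/k)$.

Since $p\nmid h(k)$, class field theory shows that the $x_v$ with $v\in S\smallsetminus S_0$ generate $\Gamma_S$ minimally. Let $F_S$ be the free pro-$p$ group on these symbols and let $R_S=\ker(F_S\to\Gamma_S)$. An element of $k^\times$ which generates the $p$th power of an ideal and is a local $p$th power on $S$ is a $p$th power. In this situation, Koch's theorem \cite[Thms.~11.3, 11.4]{Koc02} says that $R_S$ is normally generated by the relators
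\begin{equation}\label{eq:relator}
 y_vx_vy_v^{-1}x_v^{-\N v},\qquad v\in S,
\end{equation}
where the elements $y_v$ ($v\in S$) and $x_v$ ($v\in S_0$) are replaced by any lifts to $F_S$. We index these $|S|+u$ elements by a set $S^+\supset S$, the index $v\in S$ referring to $y_v$.

For each $a\in\Omega^+$, choose such a lift $w_a\in F_\Omega$ independently and uniformly at random. Let $w_a^S$ be its image under the retraction $F_\Omega\to F_S$ which kills the other generators. This retraction maps $R_\Omega$ onto $R_S$, so $w_a^S$ is again a uniformly random lift. The \emph{$S$-data} are the $w_a^S$ for $a\in S^+$, together with the restrictions to $k_S(\mu_{p^\infty})$ of the $\iota_v$ for $v\in S$. Note that $k_S\cap k(\mu_{p^\infty})=k$, as this intersection is an unramified abelian $p$-extension.

\subsection{Duality}
The next lemma is standard, but we need a precise form of it.

\begin{lemma}\label{lem:duality}
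Let $Q\to\bar Q$ be a surjection of pro-$p$ groups with finite abelian kernel $M$, and let $\bar\rho:G_k\to\bar Q$ be finitely ramified. For each prime $v$, let $\rho_v:G_{k_v}\to Q$ lift $\bar\rho$ and let $L_v\subset H^1(k_v,M)$ be a subgroup. Assume that for almost all $v$, the lift $\rho_v$ is unramified and $L_v=H^1_{\mathrm{ur}}(k_v,M)$. Put $M^*=\Hom(M,\bar k^\times)$, and let $\Sel^*\subset H^1(k,M^*)$ consist of the classes orthogonal to every $L_v$.
\begin{enumerate}
\item If $eM=0$ and $L/k$ is a finite Galois $p$-extension such that $G_L$ acts trivially on $M$, then $H^1(k,M^*)\to H^1(L(\mu_e),M^*)$ is injective.
\item There is a character $\epsilon$ of $\Sel^*$ such that the number of lifts $\rho:G_k\to Q$ of $\bar\rho$ with $[\rho\rho_v^{-1}]\in L_v$ for all $v$ is
\[
 |M|^{-u}\prod_v\frac{|L_v|}{|H^0(k_v,M)|}\sum_{\xi\in\Sel^*}\epsilon(\xi).
\]
Twisting one $\rho_q$ by a cocycle $\kappa$ multiplies $\epsilon(\xi)$ by $\ee(\langle\kappa,\xi\rangle_q)$.
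\end{enumerate}
\end{lemma}

\begin{proof}
As $\mu_p\not\subset k$, the group $\Gal(L(\mu_e)/k)$ has a central element which acts on $M^*$ as a scalar not congruent to $1$ modulo $p$. So all its cohomology with coefficients in $M^*$ vanishes. This gives (1) and $H^0(k,M^*)=0$.

By (1) and Chebotarev's theorem $\Sha^1(k,M^*)=0$, so $\Sha^2(k,M)=0$ by Poitou--Tate duality \cite[\S8.6]{NSW08}. Hence $\bar\rho$ has a global lift $\rho_0$. Write $\rho_v=c_v\rho_0$ and put $\epsilon(\xi)=\ee(\sum_v\langle c_v,\xi\rangle_v)$. By Poitou--Tate duality again, a lift as in (2) exists if and only if $\epsilon=1$. In that case the lifts form a torsor under the group of cocycles whose classes lie in every $L_v$. The order of this group is given by the Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW08}: each of the $u+1$ infinite places contributes $|M|^{-1}$, and passing from classes to cocycles contributes $|M|/|H^0(k,M)|$.
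\end{proof}

\subsection{Adding one prime}
Let $\cC\subset\Omega\smallsetminus S$ be a set of primes with the same norm modulo $e$. We call $\cC$ \emph{$(S,d,\eta)$-uniform} if the following holds. Let $L/k$ be any Galois extension of degree at most $d$ which contains $\mu_e$, is a $p$-extension of $k(\mu_p)$, and is unramified outside $S$ and $p$. Then for $q$ uniformly random in $\cC$, the law of $y_q\in\Gal(L/k)$ is within $\eta$, in total variation, of the uniform law on the elements acting on $\mu_e$ as $\N q$.

Now let $\bar\sigma:F_S\to\bar Q$ be a surjection onto a finite group, and let $M$ be a $(\Z/e\Z)[\bar Q]$-module generated by one element $m$. For $q\in\cC$, put $S'=S\cup\{q\}$ and extend $\bar\sigma$ to $\sigma:F_{S'}\to M\rtimes\bar Q$ by $x_q\mapsto m$. For $a\in S^+$ write $\sigma(w_a^{S'})=m_a\bar\sigma(w_a^S)$ with $m_a\in M$.

\begin{proposition}\label{prop:one}
Suppose that $\cC$ is $(S,e|\bar Q||M|,\eta)$-uniform and that $q$ is uniformly random in $\cC$. Conditionally on the $S$-data, the tuple $((m_a)_{a\in S^+},\bar\sigma(w_q^S))$ takes each value in $M^{S^+}\times\bar Q$ with probability
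\[
 |M|^{-|S^+|}|\bar Q|^{-1}+O(|M|^{2|S|}\eta).
\]
\end{proposition}

\begin{proof}
Let $Q=M\rtimes F_S$ and lift $\sigma$ to the surjection $\tilde\sigma:F_{S'}\to Q$. Fix a target value. It amounts to elements $\beta_a\in Mw_a^S$ and $b\in\bar Q$. Let $R\subset Q$ be the normal subgroup generated by $bm-(\N q)m\in M$ and by the relators \eqref{eq:relator} for $v\in S$, evaluated with the $\beta_a$ as lifts. Then $Q_1=Q/R$ is an extension of $\Gamma_S$ by $M_1=M/(M\cap R)$. Put $\bar Q_1=\bar Q/\bar\sigma(R_S)$. Consider the event
\[
 \mathcal E:\qquad \tilde\sigma(w_a^{S'})\equiv\beta_a \bmod R\quad(a\in S^+),\qquad \bar\sigma(w_q^S)\equiv b\bmod\bar\sigma(R_S).
\]
On $\mathcal E$, the relators of $\Gamma_{S'}$ map to elements of $R$ which are congruent to its chosen generators modulo $R^p[R,Q]$. Hence $\tilde\sigma(R_{S'})=R$. It follows that $\mathcal E$ is equivalent to two conditions. The first is that $y_q$ maps to $b$ in $\bar Q_1$. The second is that some $\rho:\Gamma_{S'}\to Q_1$ over $\Gamma_S$ has $\rho(x_q)=m$ and takes the prescribed values on $x_v,y_v$ for all $v\in S$. Such a $\rho$ is unique, being induced by $\tilde\sigma$.

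In particular $\mathcal E$ depends only on the embeddings. Given these, the $w_a^{S'}$ are independent and uniform in cosets of $R_{S'}\cap\tilde\sigma^{-1}(M)$, and $w_q^S$ is independently uniform in a coset of $R_S$. So, given $\mathcal E$, the target is attained with probability
\begin{equation}\label{eq:givenE}
 |M\cap R|^{-|S^+|}\,|\bar\sigma(R_S)|^{-1}.
\end{equation}

We calculate $\Pr(\mathcal E)$ by applying Lemma \ref{lem:duality} to $Q_1\to\Gamma_S$. For $v\in S$, let $\rho_v$ have the prescribed values and let $L_v=0$. At all other primes take unramified lifts and unramified classes. The resulting $\Sel^*$ and $\epsilon$ do not depend on $q$. Now fix $q$ and $\iota_q$ such that $y_q$ maps to $b$ in $\bar Q_1$. As $bm=(\N q)m$ in $M_1$, there is a local cocycle $\kappa$ with $\kappa(x_q)=m$ and $\kappa(y_q)=0$, and we twist $\rho_q$ by it. For $\xi\in\Sel^*$, the formula for the tame local pairing gives $\ee(\langle\kappa,\xi\rangle_q)=\xi(y_q)(m)^{\pm1}$, with a fixed sign.

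The lemma now counts the lifts $\rho$ which have $\rho(x_q)=m$ and are $M_1$-conjugate to $\rho_v$ at each $v\in S$. Each of them maps $\ker(\Gamma_{S'}\to\Gamma_S)$ onto $M_1$. Given the $S$-data, the pairs $(x_v,y_v)$ are independent, and each is invariant in law under conjugation by this kernel. So $\rho$ takes exactly the prescribed values with probability $\prod_{v\in S}|H^0(k_v,M_1)|/|M_1|$. These events are disjoint for distinct $\rho$, whence
\[
 \Pr(\mathcal E\mid q,\iota_q)=|M_1|^{-|S|-u}\sum_{\xi\in\Sel^*}\epsilon(\xi)\,\xi(y_q)(m)^{\pm1}.
\]

It remains to average over $q$ and $\iota_q$. The term $\xi=0$ contributes $|M_1|^{-|S^+|}|\bar Q_1|^{-1}+O(\eta)$. Let $L_0$ be obtained by adjoining $\mu_e$ to the field cut out by $\bar Q_1$. If $\xi\neq0$, then $\xi(G_{L_0})$ is a non-zero submodule of $M_1^*$, by Lemma \ref{lem:duality}(1). It does not annihilate the generator $m$, so $y\mapsto\xi(y)(m)$ has mean zero on each coset of $G_{L_0}$. This function factors through a field to which uniformity applies, so $\xi$ contributes $O(\eta)$. Finally, $\Gamma_S$ has at most $|M_1|^{|S|-u}$ cocycles with values in $M_1$. Applying Lemma \ref{lem:duality}(2) to the split extension therefore gives $|\Sel^*|\leq|M_1|^{2|S|}$. Multiplying by \eqref{eq:givenE} completes the proof.
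\end{proof}

\subsection{Magnus expansions}
Let $F$ be a free pro-$p$ group of finite rank, with lower central series $\gamma_nF$. The Magnus expansion sends each generator to $1+X$, where the $X$ are non-commuting variables. Write $w[\alpha]\in\Z_p$ for the coefficient of the non-empty monomial $\alpha$ in the expansion of $w$. By the theorem of Magnus and Witt, the coefficients of degree less than $n$ embed $F/\gamma_nF$ in a power of $\Z_p$. On $\gamma_nF$, the coefficients of degree $n$ are homomorphisms with common kernel $\gamma_{n+1}F$.

A \emph{phase of degree $n\geq1$} is a function $\Psi(w)=\sum_{|\alpha|\leq n}\theta_\alpha w[\alpha]$, with $\theta_\alpha\in\Q_p/\Z_p$, which is non-zero on some commutator $[z_1,\dots,z_n]$ of generators. The following is analogous to the decomposition into vertical characters in \cite{GT12}.

\begin{lemma}\label{lem:magnus}
A locally constant function $f$ on $F/\gamma_{c+1}F$ is the sum of its mean and a finite linear combination of functions $\ee(\Psi)$, where the $\Psi$ are phases of degree at most $c$.
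\end{lemma}

\begin{proof}
Let $f_n$ be the average of $f$ over the cosets of $\gamma_{n+1}F$. Each $f_n-f_{n-1}$ is a finite sum of locally constant functions $g$ satisfying $g(zw)=\ee(\xi(z))g(w)$ for $z\in\gamma_nF$, where $\xi$ is a non-zero homomorphism $\gamma_nF/\gamma_{n+1}F\to\Q_p/\Z_p$. As $\Q_p/\Z_p$ is injective, $\xi$ is the restriction of a combination $\Psi_0$ of coefficients of degree $n$. Then $g\,\ee(-\Psi_0)$ is a locally constant function of the coefficients of degree less than $n$. Extend it to the ambient power of $\Z_p$ and take its Fourier expansion.
\end{proof}

\subsection{The Chebotarev density theorem}
We use the following result of Lemke Oliver and Smith \cite[Def.~1.8, Thm.~1.9]{LOS24}. Given $k$, $d$ and $0<\varepsilon<1$, there are $C,c>0$ and a set of \emph{bad} Galois extensions of $k$ with two properties. First, there are $O(\Delta^{2\varepsilon})$ bad extensions of degree at most $d$ and absolute discriminant at most $\Delta$. Second, if a non-trivial Galois extension $L/k$ of degree at most $d$ is not bad, then every faithful irreducible character $\chi$ of $\Gal(L/k)$ satisfies
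\begin{equation}\label{eq:cheb}
 \sum_{\N v\leq H}\chi(\mathrm{Frob}_v)\ll H\exp(-c\sqrt{\log H})\qquad\text{for }H\geq(\log\Delta_L)^C.
\end{equation}

\begin{lemma}\label{lem:boxes}
Fix $d$. After removing $O(B\exp(-\delta\ell^2))$ tuples, the set $\cV$ of Theorem \ref{thm:equi} is a disjoint union of boxes $\cC_1\times\dots\times\cC_r$ with the following properties.
\begin{enumerate}
\item The $\cC_i$ are disjoint. For $i\leq s$ they are singletons, and for $i>s$ we have $|\cC_i|\geq\N v^{1/2}$ for all $v\in\cC_i$.
\item Let $j>s$. Let $S$ consist of $S_0$ and two independent random primes from each $\cC_i$ with $i\neq j$. Outside an event of negligible probability, $\cC_j$ is $(S,d,O(\exp(-\ell^4)))$-uniform.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide $(\exp(\ell^{10}),\infty)$ into intervals whose endpoints have ratio $\lambda=1+\exp(-\ell^2)$. Sort the primes which are not small into cells, according to the interval containing $\N v$ and the class of $\N v$ modulo $e$. Only a negligible proportion of the ideals of norm at most $B$ have two prime factors in the same interval, or have norm greater than $B\lambda^{-r}$. This gives the boxes, and (1) follows from the prime ideal theorem.

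Take $\varepsilon=1/(16d)$. To each bad $L$ of degree at most $d$ with $\Delta_L>\exp(\ell^2)$, attach the product $\fb$ of its ramified primes outside $S_0$ and $p$. Then $\Delta_L\ll\N\fb^d$, so $\N\fb\gg\exp(\ell^2/d)$ and there are $O(Z^{1/8})$ such $L$ with $\N\fb\leq Z$. Put $\beta(\fn)=\sum_\fb(\N\gcd(\fb,\fn)/\N\fb)^{1/2}$. Then
\[
 \sum_{\N\fn\leq B}\beta(\fn)\ll B\sum_\fb\N\fb^{-1/2}\sum_{\mathfrak d\mid\fb}\N\mathfrak d^{-1/2}\ll B\exp(-\delta\ell^2).
\]
Discard the boxes on which the mean of $\beta(v_1\cdots v_r)$ exceeds $\exp(-\delta\ell^2/2)$, and decrease $\delta$. In a remaining box, choose two tuples independently and let $\fn$ be the product of the first. By (1), the probability given $\fn$ that some $\fb$ is supported on the two tuples is at most $\beta(\fn)$. So with negligible probability of failure, no $\fb$ is supported on $S$.

In that case, let $L$ be as in the definition of uniformity, so that $\log\Delta_L\ll\log B$. A non-trivial irreducible character of $\Gal(L/k)$ is a faithful character for some subfield $L'$, and either $L'$ is not bad or $\Delta_{L'}\leq\exp(\ell^2)$. In both cases the bound in \eqref{eq:cheb} holds for $H\geq\exp(\ell^{10})$. In the second case this is the effective Chebotarev theorem of Lagarias and Odlyzko \cite{LO77}, which applies for $\log H\gg(\log\Delta_{L'})^2$. Exceptional zeros cause no harm: by \cite[Thm.~3]{Sta74} they come from an extension of $k$ of degree at most $2$ inside $L'$, and every such extension lies in $k(\mu_p)$. Character orthogonality now gives (2).
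\end{proof}

\subsection{Proof of Theorem \ref{thm:equi}}
We may enlarge $e$ in terms of $E$, and we take $d$ large in terms of $E$ and $e$. It suffices to average over one box of Lemma \ref{lem:boxes}.

Let $I$ be the set of $i>s$ for which $\tau_i$ is popular, so $|I|\geq r-s-|E|^2$. Put $S=S_0\cup\{v_1,\dots,v_r\}$. Call the elements of $S^+$ other than the $v_i$ with $i\in I$ \emph{frozen}. Define $\sigma:F_S\to E$ by $x_{v_i}\mapsto\tau_i$. By Koch's theorem, the required homomorphism exists if and only if $r+u$ equations $\sigma(w_a^S)=\phi_a$ hold. These prescribe the image of each $y_{v_i}$, and that of $x_v$ for each $v\in S_0$, the latter being $1$ if $v$ does not occur in $\bv$. We may assume that $\sigma$ is surjective, since otherwise $P(\bv)=0$.

Let $H\subset E$ be generated by the images of the frozen generators of $F_S$. Let $F'$ be free pro-$p$ on symbols $x_{i,h}$ with $i\in I$ and $h\in H$, with $H$ acting by translation on $h$. Then $\sigma$ factors through $F'\rtimes H$, where $x_{v_i}\mapsto x_{i,1}$ for $i\in I$. Write $w_a'h_a$ for the image of $w_a^S$, and let $E_0=\sigma(F')$. Thus $E=E_0H$.

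We sum over the possible values $h_a^0$ of the $h_a$, and expand each indicator function $\one(\sigma(w_a')=\phi_a(h_a^0)^{-1})$. To do so, we apply Lemma \ref{lem:magnus} to the free group on the set $\{h\tau_ih^{-1}:h\in H,\ i\in I\}\subset E$ and pull back to $F'$. Only boundedly many expansions arise, so we may assume that $e$ kills all their coefficients $\theta_\alpha$. The degrees are less than $|E|$. The coefficient of a monomial in a pulled-back phase depends only on the elements $h\tau_ih^{-1}$ attached to its letters.

The product of the means contributes
\[
 |E_0|^{-r-u}\Pr(\phi_ah_a^{-1}\in E_0\text{ for all }a).
\]
If the popular elements generate $E$, this equals $|E|^{-r-u}$. In general, apply Proposition \ref{prop:one} with $M=0$ and $\bar Q=H$ to each $v_i$ with $i\in I$ in turn. It shows that the $h_{v_i}$ are jointly uniform in $H$ up to a negligible error. So the contribution is at most $|E_0|^{-r-u}[E:E_0]^{-|I|}\leq|E|^{-|I|}$, up to a negligible error.

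There remain $\exp(O(r))$ terms, with coefficients of size $\exp(O(r))$, of the form
\[
 \mathcal M=\E\prod_a\one(h_a=h_a^0)\,\ee(\Psi_a(w_a')).
\]
Here each $\Psi_a$ is zero or a phase, and not all of them are zero. We must show that $\mathcal M$ is negligible.

\emph{Choice of variables.} The \emph{support} of a term $w_a'[\alpha]$ is the set of $i\in I$ occurring in $\alpha$, together with $i$ if $a=v_i$ is not frozen. Its \emph{length} is $|\alpha|$ if $a$ is frozen and $|\alpha|+1$ otherwise. Killing a generator which does not occur in $\alpha$ leaves the coefficient of $\alpha$ unchanged. So once the embeddings and the $w_a\in F_\Omega$ are fixed, the term depends only on the frozen primes and on the $v_i$ with $i$ in its support.

Let $n$ be the largest length that occurs. Suppose that it occurs in $\Psi_{a_0}$, of degree $n_0$. There is a commutator
\[
 z=[x_{i_1,h_1},\dots,x_{i_{n_0},h_{n_0}}]\quad\text{with}\quad\Psi_{a_0}(z)\neq0.
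\]
By popularity we may take $i_1,\dots,i_{n_0}$ to be distinct, with no $v_{i_l}$ equal to $a_0$. If $a_0$ is frozen, put $j=i_1$; otherwise define $j$ by $a_0=v_j$. Then $J=\{j,i_1,\dots,i_{n_0}\}$ has exactly $n$ elements. Let $\Theta$ be the part of $\sum_a\Psi_a(w_a')$ formed by the terms whose support contains $J$. By the maximality of $n$, these terms have support exactly $J$ and involve each index in $J$ exactly once.

\emph{Differencing.} Put $q=v_j$. Apart from $\ee(\Theta)$ and $\one(h_q=h_q^0)$, every factor in $\mathcal M$ is independent of some $v_i$ with $i\in J$. Apply the Cauchy--Schwarz inequality once for each $i\in J\smallsetminus\{j\}$, replacing $v_i$ by two independent copies $v_i^0,v_i^1$ and removing the factors independent of $v_i$. This gives
\begin{equation}\label{eq:CS}
 |\mathcal M|^{2^{n-1}}\leq\bigl|\E\,\bigl[b\,\one(h_q=h_q^0)\,\ee(\Xi)\bigr]\bigr|,\qquad
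 \Xi=\sum_{\omega\in\{0,1\}^{J\smallsetminus\{j\}}}(-1)^{|\omega|}\Theta((v_i^{\omega_i})_i,q).
\end{equation}
From now on, let $S$ consist of $S_0$ and all the primes in \eqref{eq:CS} other than $q$. The factor $b$ has $|b|\leq1$ and depends only on $S$ and the $S$-data. At negligible cost we may assume that $v_i^0\neq v_i^1$ for all $i$ and that $\cC_j$ is $(S,d,O(\exp(-\ell^4)))$-uniform.

\emph{Cancellation in $q$.} Take variables $X_{v,h}$, where $h\in H$ and $v$ is $q$ or one of the $v_i^0,v_i^1$. Let $\mathcal A$ be the free $\Z/e\Z$-algebra on these, modulo the monomials of degree greater than $n$ and those of degree at least $2$ in the $X_{q,h}$. Map $F_{S\cup\{q\}}$ to $\mathcal A^\times\rtimes H$ as follows. For $v$ as above send $x_v$ to $1+X_{v,1}$, send the frozen generators to their images in $H$, and send the remaining generators to $1$. The image is $M\rtimes\bar Q$, where $\bar Q$ is the image of $F_S$ and $M$ is the normal closure of $1+X_{q,1}$. The group $M$ is abelian and killed by $e$, and both groups have bounded order.

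The index $j$ occurs exactly once in each term of $\Xi$. Hence $\Xi$ and $h_q$ are functions of the $S$-data and of the tuple $((m_a),\bar\sigma(w_q^S))$ in Proposition \ref{prop:one}. At negligible cost we may replace this tuple by a uniformly random one.

View $z$ in $M\rtimes\bar Q$, using the primes $v_i^0$. If $a_0$ is frozen then $z\in M$, and we multiply $m_{a_0}$ by $z$. Otherwise $z\in\bar Q$, and we multiply $\bar\sigma(w_q^S)$ on the left by $z$. Either operation preserves the uniform law and $h_q$. All terms of $\Xi$ attached to $a_0$ have degree $n_0$, and $z-1$ begins with a multilinear expression of degree $n_0$. So only the summand $\omega=0$ changes, and it changes by $\Psi_{a_0}(z)\neq0$. Therefore $\one(h_q=h_q^0)\ee(\Xi)$ has mean zero, and $\mathcal M$ is negligible. \qed

\section{Distribution of class groups}

We now deduce our main theorems from Theorem \ref{thm:equi}. We begin with the behaviour of the ramified primes.

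\subsection{Typical extensions}
A \emph{type} is a pair $t=(\tau,\phi)\in G^2$ with $\tau\neq1$, such that $\phi\tau\phi^{-1}=\tau^{\N v}$ for infinitely many $v\in\cP$. We call these $v$ \emph{compatible} with $t$. They have density $|G|\delta_t$, where $\delta_t^{-1}=|G|[k(\mu_{\ord\tau}):k]$. Every commuting pair with $\tau\neq1$ is a type.

Choose a $G$-extension with $\Phi(K)\leq B$ uniformly at random, and let $v_1<\dots<v_r$ be its ramified primes. The image of $(x_{v_i},y_{v_i})$ in $G^2$ is a type $t_i$. The \emph{profile} of $K$ is $(s;t_1,\dots,t_r)$, where $s$ is the number of small $v_i$. Let $n_t$ be the number of $i$ with $t_i=t$. Let $\cV$ be the set of increasing tuples, with product of norm at most $B$ and with $s$ small members, which are compatible with $t_1,\dots,t_r$. We call the profile \emph{typical} if
\begin{enumerate}
\item[(a)] $s\leq\ell^{1/4}$, and $|n_t-\delta_t\ell|\leq\ell^{2/3}$ for all $t$;
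\item[(b)] $|\sum_ta_tn_t|\geq\ell^{1/3}$ for all non-zero integer vectors with $\max|a_t|\leq\kappa(B)$;
\item[(c)] $|\cV|\geq B\exp(-\ell^{3/2})$.
\end{enumerate}
Here $\kappa(B)$ tends to infinity sufficiently slowly.

\begin{lemma}\label{lem:typical}
The variables $(n_t-\delta_t\ell)/\sqrt{\delta_t\ell}$ converge in law to independent standard Gaussians. The profile is typical with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Give each profile the weight $|G|^{-r-u}|\cV|$. The generating series for these weights, with $z_t$ marking $n_t$, is
\[
 |G|^{-u}\prod_{v\in\cP}\Bigl(1+|G|^{-1}\N v^{-w}\sum_{t\text{ compatible with }v}z_t\Bigr).
\]
Up to an absolutely convergent product near $w=1$, this is a product of complex powers of $L$-functions of characters of $\Gal(k(\mu_{|G|})/k)$. The Selberg--Delange method \cite[Ch.~II.5]{Ten15} shows that the total weight is $W\sim cB(\log B)^{\sum\delta_t-1}$ with $c>0$. It also shows that $\prod z_t^{n_t}$ has weighted mean $(1+o(1))\exp(\ell\sum\delta_t(z_t-1))$ when $z_t\to1$ on the unit circle. This gives the central limit theorem for the weights.

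We compare the weights with the true counts. A squarefree ideal with $r$ prime factors supports at most $|G|^r$ extensions. So for $A$ large, the profiles with $r>A\ell$ contribute $o(W)$ to both. There are $\exp(O(\ell))$ other profiles, so the errors in Theorem \ref{thm:equi} sum to $o(W)$, as do the weights of the profiles failing (c). By that theorem, the expected number of extensions with a given profile is at most $O(|G|^s)$ times its weight, up to the error term. The standard upper bound for sums of multiplicative functions \cite[Thm.~III.3.5]{Ten15} shows that the weighted sums of $(2|G|)^s$ and of $|G|^s2^{-n_t}$ are at most $\ell^{O(1)}W$ and $\ell^{O(1)}\exp(-\delta_t\ell/2)W$ respectively. Hence the profiles with $s>\ell^{1/4}$, or with some $n_t<\delta_t\ell/2$, also contribute $o(W)$ to both.

For the remaining profiles every non-trivial element of $G$ is popular, so the count equals the weight up to the error term. Conditions (a) and (b) now follow from the central limit theorem.
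\end{proof}

For the rest of this section, $\E$ and $\Pr$ are conditional on a typical profile, and all estimates are uniform in that profile.

For a type $t=(\tau,\phi)$, let $D_t=\langle\tau\rangle\rtimes\Z_p$, where the generator $y$ of $\Z_p$ acts as $\phi$. Write $x$ for $\tau\in D_t$. There is a map $D_t\to G$ with $(x,y)\mapsto t$, and $D_t$ is a quotient of $G_{k_v}$ for every compatible $v$. We identify homomorphisms and cocycles on $D_t$ with their values at $(x,y)$.

\begin{proposition}\label{prop:moment}
Fix a surjection $E\to G$ of finite $p$-groups with kernel $U$. For each type $t$, fix a non-empty set $Z_t\subset E^2$ of homomorphisms $D_t\to E$ lifting $t$. Count the surjections $G_k\to E$ which lift the given $G$-extension, are unramified outside $\bv$, and send each $(x_{v_i},y_{v_i})$ into $Z_{t_i}$. If the first coordinates of the elements of the $Z_t$ generate $E$, the expected number of these is
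\[
 (1+o(1))\,|U|^{-u}\prod_t(|Z_t|/|U|)^{n_t}.
\]
Otherwise there are none.
\end{proposition}

\begin{proof}
The image of a lift is generated by inertia, since $p\nmid h(k)$. This gives the last claim. For the first, sum Theorem \ref{thm:equi} over those elements of $\prod_iZ_{t_i}$ whose first coordinates generate $E$. By (a), for all but a proportion $\exp(-c\ell)$ of the elements of $\prod_iZ_{t_i}$, every possible first coordinate is popular. Each such element contributes $|E|^{-r-u}|\cV|$. Each exceptional element contributes at most $\exp(O(\ell^{1/4}))$ times as much. Now divide by the count $(1+o(1))|G|^{-r-u}|\cV|$ for $G$. The error terms are admissible by (c).
\end{proof}

\subsection{The genus order}
For a lattice $T$ spanning $V$, put
\[
 Z_t(T)=Z^1(D_t,T)\subset T^2,\qquad c_t(T)=|H^1(\langle\tau\rangle,T)^\phi|.
\]
Define $Z_t(V)$ in the same way, so that $Z_t(T)=Z_t(V)\cap T^2$. We have $c_K=\prod_tc_t^{n_t}$ and $c_t(T)\leq|G|^{\dim V}$.

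\begin{lemma}\label{lem:index}
If $T\subset T'$ span the same space, then
\[
 [Z_t(T'):Z_t(T)]=[T':T]\,c_t(T')/c_t(T).
\]
If $0\to T_1\to T_2\to T_3\to0$ is an exact sequence of lattices, then $c_t(T_2)\leq c_t(T_1)c_t(T_3)$, with equality if and only if $Z_t(T_2)\to Z_t(T_3)$ is surjective.
\end{lemma}

\begin{proof}
For the first claim, compare for $T$ and $T'$ the exact sequences
\begin{gather*}
 0\to T^{D_t}\to T\to Z_t(T)\to H^1(D_t,T)\to0,\\
 0\to T^{D_t}\to T^\tau\xrightarrow{\phi-1}T^\tau\to H^1(D_t,T)\to H^1(\langle\tau\rangle,T)^\phi\to0.
\end{gather*}
For the second, split the sequence over $\Q_p$. Then $T_2$ and $T_1\oplus T_3$ have the same volume. The ratio of the volumes of $Z_t(T_1\oplus T_3)$ and $Z_t(T_2)$ is the index of the image of $Z_t(T_2)$ in $Z_t(T_3)$. Now apply the first claim.
\end{proof}

\begin{lemma}\label{lem:order}
The lattice $\Lambda_K$ exists, and is an order contained in $|G|^{-1}\Z_p[G]$. A lattice is optimal if and only if it is a $\Lambda_K$-module.
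\end{lemma}

\begin{proof}
By Lemma \ref{lem:index}, the maximum of $c_K$ is multiplicative in direct sums of representations. It follows that direct sums, saturated sublattices and torsion-free quotients of optimal lattices are optimal. In particular, so is the intersection of two optimal lattices in the same space. Some multiple of any optimal lattice in $\Q_p[G]$ contains $1$, so $\Lambda=\Lambda_K$ exists.

Let $T$ be optimal and $w\in T$. The map $a\mapsto(a,aw)$ identifies $\{a\in\Lambda:aw\in T\}$ with a saturated sublattice of $\Lambda\oplus T$. So this lattice is optimal and contains $1$, and it therefore equals $\Lambda$. Thus $\Lambda T\subset T$. Taking $T=\Lambda$ shows that $\Lambda$ is an order, and integrality of the trace gives $|G|\Lambda\subset\Z_p[G]$. Conversely, every $\Lambda$-lattice is a quotient of some $\Lambda^n$, so is optimal.
\end{proof}

Now suppose that the profile is typical, and put $\Lambda=\Lambda_K$. Let $T$ be a $\Lambda$-lattice of bounded rank and $T'$ any lattice spanning the same space. For large $B$, condition (b) gives
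\begin{equation}\label{eq:gap}
 \begin{cases}
 c_t(T')=c_t(T)\text{ for every }t,&\text{if $T'$ is a $\Lambda$-module},\\
 c_K(T')\leq p^{-\ell^{1/3}}c_K(T),&\text{otherwise.}
 \end{cases}
\end{equation}
Let $\mathcal R_t$ be the set of $(a,b)\in\Lambda^2$ such that $ac(x)+bc(y)=0$ for all cocycles $c:D_t\to\Q_p[G]$. Then $P_t=\Lambda^2/\mathcal R_t$ is a $\Lambda$-lattice, and $Z_t(T)=\Hom_\Lambda(P_t,T)$ for all $\Lambda$-lattices $T$. For any $\Lambda$-module $U$, we define $Z_t(U)=\Hom_\Lambda(P_t,U)\subset U^2$.

\begin{lemma}\label{lem:blocks}
For large $B$ the following hold.
\begin{enumerate}
\item The functor $Z_t$ on $\Lambda$-modules is exact, and $|Z_t(U)|=|U|$ for finite $U$.
\item For each normal subgroup of $G$, the order $\Lambda$ contains the central idempotent belonging to the irreducible representations with that kernel. In particular $\Lambda=\Z_p\times\Lambda'$.
\item For each simple $\Lambda'$-module $S$ there is a type $t$ with $Z_t(S)=S\times0$.
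\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:gap} we have $c_t(\Lambda^2)=c_t(\mathcal R_t)c_t(P_t)$. So $Z_t(\Lambda^2)\to Z_t(P_t)$ is surjective by Lemma \ref{lem:index}, which means that $P_t$ is projective. It suffices to check the formula for $|Z_t(U)|$ on simple modules $\Lambda/\mathfrak m$, where it follows from Lemma \ref{lem:index} and \eqref{eq:gap}. This proves (1).

Let $V,V'$ be irreducible $\Q_p[G]$-modules with $\ker V'\not\subset\ker V$. As $G$ is a $p$-group, some $z\in\ker V'$ has non-trivial central image in $G/\ker V$. Then $z-1$ is invertible on $V$. For $t=(z,1)$ we therefore have
\[
 Z_t(V)=V\times0,\qquad Z_t(V')=0\times V'.
\]
By (1), the same formulae hold for subquotients of $\Lambda$-lattices in $V$ and $V'$. Taking $V'$ trivial gives (3). We also see that $V$ and $V'$ have no simple subquotient in common, so no primitive idempotent of $\Lambda$ is non-zero on both. Writing $1$ as a sum of orthogonal primitive idempotents gives (2).
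\end{proof}

\subsection{The module $Y_K$}\label{sec:Y}
Let $H_K$ be the Hilbert $p$-class field of $K$. We define $Y_K$ to be the $\Lambda'$-module generated by symbols $d\gamma$, for $\gamma\in\Gal(H_K/k)$, subject to
\[
 d(\gamma\gamma')=d\gamma+\gamma\,d\gamma',\qquad a\,dx_{v_i}+b\,dy_{v_i}=0\quad\text{for }(a,b)\in\mathcal R_{t_i}.
\]
Coboundaries satisfy the local relations, so $Y_K$ does not depend on the embeddings. Define $Y_0$ in the same way, with $G$ in place of $\Gal(H_K/k)$ and with the relations $a\,d\tau+b\,d\phi=0$ for all types. Every type occurs in a typical profile, so $Y_0$ is the quotient of $Y_K$ by the $d\gamma$ with $\gamma\in\Gal(H_K/K)$. This gives the exact sequence in the introduction.

For any lattice $T$ spanning $V$, let $Z_K(V/T)$ be the group of cocycles whose class lies in $\Sha_K(T)$. At a ramified prime of type $t$, the cocycles in $V$ with unramified class are exactly those inflated from $D_t$. So $Z_K(V/T)$ consists of the cocycles on $\Gal(H_K/k)$ whose values at each $(x_{v_i},y_{v_i})$ lie in $Z_{t_i}(V)/Z_{t_i}(T)$. If $T$ is a $\Lambda'$-lattice, Lemma \ref{lem:blocks}(1) gives
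\[
 Z_K(V/T)=\Hom_{\Lambda'}(Y_K,V/T).
\]
The coboundaries are the image of $\Hom_{\Lambda'}(Y_K,V)$, since $\Gal(H_K/k)$ is finite. Hence $\Sha_K(T)=\Ext^1_{\Lambda'}(Y_K,T)$. Also $\Sha_K(\Z_p)=0$ as $p\nmid h(k)$, so $\Sha_K(\Lambda)=\Sha_K(\Lambda')$.

For lattices $T\subset T'$ in $V$ and $U=T'/T$, put $Z_t(U)=Z_t(T')/Z_t(T)$. This agrees with the previous definition when both are $\Lambda$-lattices. For a $G$-submodule $U'=T''/T$ of $U$ we have $Z_t(U')=Z_t(U)\cap (U')^2$, and Lemma \ref{lem:index} gives
\begin{equation}\label{eq:tam}
 \cT(U'):=\prod_t(|Z_t(U')|/|U'|)^{n_t}=c_K(T'')/c_K(T).
\end{equation}

\begin{proposition}\label{prop:Ymoment}
Fix $\Lambda$ and a surjection $Y\to Y_0$ of $\Lambda'$-modules with finite kernel $U$. For typical profiles with genus order $\Lambda$, we have
\[
 \E\,|\Sur_{Y_0}(Y_K,Y)|=|U|^{-u}+o(1).
\]
\end{proposition}

\begin{proof}
Write $U$ as a quotient of two $\Lambda'$-lattices. By \eqref{eq:gap} and \eqref{eq:tam}, a $G$-submodule $U'\subset U$ has $\cT(U')=1$ if it is $\Lambda$-stable, and $\cT(U')=o(1)$ otherwise.

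Let $E$ be the group of $(y,g)\in Y\rtimes G$ such that $y$ maps to $dg\in Y_0$. It is an extension of $G$ by $U$. The elements of $Z_t(Y)$ above $(d\tau,d\phi)$ give a set $Z_t\subset E^2$, which is a coset of $Z_t(U)$ by Lemma \ref{lem:blocks}(1). Homomorphisms $Y_K\to Y$ over $Y_0$ correspond to lifts $\rho:G_k\to E$ which are unramified outside $\bv$ and satisfy the local conditions $Z_t$.

We claim that the first coordinates of the $Z_t$ generate $E$. If not, they are killed by a non-zero homomorphism $\lambda:E\to\F_p$. As they generate $G$, the group $U'=U\cap\ker\lambda$ is a $G$-submodule of index $p$. All first coordinates of $Z_t(U)$ lie in $U'$, so $[Z_t(U):Z_t(U')]\leq p$ and $\cT(U')\geq1$. Thus $U'$ is $\Lambda$-stable, and $U/U'$ contradicts Lemma \ref{lem:blocks}(3).

By Proposition \ref{prop:moment}, the expected number of surjective $\rho$ is therefore $|U|^{-u}+o(1)$. Each gives a surjection $Y_K\to Y$.

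Now consider the $\rho$ with image $E'\neq E$, and put $U'=E'\cap U\neq U$. Each set $Z_t\cap(E')^2$ is empty or a coset of $Z_t(U')$. If $U'$ is not $\Lambda$-stable, the expected number of such $\rho$ is $O(\cT(U'))=o(1)$. If it is, then $\rho$ modulo $U'$ factors through $G$. So $Y_K\to Y/U'$ factors through a section of $Y/U'\to Y_0$, and is not surjective.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
By Lemma \ref{lem:order} there are finitely many possible orders. The order $\Lambda_K$ is determined by the signs of finitely many linear forms in the $n_t$, so $\delta_\Lambda$ exists by Lemma \ref{lem:typical}. We now work with typical profiles of genus order $\Lambda$.

We invert the moments following Sawin and Wood \cite{SW22}. For a simple $\Lambda'$-module $S$, put
\[
 q_S=|\End S|,\qquad x_S=\frac{|\Ext^1(Y,S)|}{|\Hom(Y,S)|\,|S|^u}.
\]
For a tuple $\mathbf j=(j_S)$ of non-negative integers, put $M_{\mathbf j}=\bigoplus S^{j_S}$. Let $\nu_{\mathbf j}$ be the number of pairs $(f,N)$, where $f\in\Sur_{Y_0}(Y_K,Y)$ and $N\subset\ker f$ is a submodule with $\ker f/N\cong M_{\mathbf j}$. Choose one extension $Y'$ in each class of $\Ext^1(Y,M_{\mathbf j})$. Then
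\[
 \sum_{Y'}|\Sur_{Y_0}(Y_K,Y')|=\nu_{\mathbf j}\,|\Aut M_{\mathbf j}|\,|\Hom(Y,M_{\mathbf j})|.
\]
By Proposition \ref{prop:Ymoment}, $\E\nu_{\mathbf j}$ tends to $|X|^{-u}\prod_Sx_S^{j_S}/|\mathrm{GL}_{j_S}(\F_{q_S})|$.

Suppose that $S$ has multiplicity $\varrho_S$ in the largest semisimple quotient of $\ker f$. Then $f$ contributes the product of Gaussian binomial coefficients $\prod_S\binom{\varrho_S}{j_S}_{q_S}$ to $\nu_{\mathbf j}$. For $n\geq1$ we have
\[
 \Bigl|\one(\varrho=0)-\sum_{j<n}(-1)^jq^{\binom j2}\binom{\varrho}{j}_q\Bigr|\leq q^{\binom n2}\binom\varrho n_q,
\]
because for $\varrho\geq1$ the sum equals $(-1)^{n-1}q^{\binom n2}\binom{\varrho-1}{n-1}_q$. Take the product over $S$ and sum over $f$. This shows that the number of isomorphisms $Y_K\to Y$ over $Y_0$ differs from
\[
 \sum_{\max j_S<n}\nu_{\mathbf j}\prod_S(-1)^{j_S}q_S^{\binom{j_S}2}
\]
by at most the sum of $\nu_{\mathbf j}\prod_S q_S^{\binom{j_S}2}$ over the non-zero $\mathbf j$ with entries in $\{0,n\}$. Take expectations, let $B\to\infty$ and then let $n\to\infty$. The error tends to zero, and Euler's identity
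\[
 \sum_{j\geq0}\frac{(-x)^jq^{\binom j2}}{|\mathrm{GL}_j(\F_q)|}=\prod_{i\geq1}(1-xq^{-i})
\]
gives $\Pr(Y_K\cong Y)\to\mu(Y)$.

To see that $\sum\mu(Y)=1$, we show that $\ker(Y_K\to Y_0)$ has order bounded in probability. Let $M$ be a finite $\Lambda'$-module. Sort the homomorphisms $Y_K\to M$ by the image of $Y_K$ in $M\oplus Y_0$. Proposition \ref{prop:Ymoment} then gives
\begin{equation}\label{eq:hom}
 \limsup\E\,|\Hom(Y_K,M)|\leq\sum_{U\subset M}|\Hom(Y_0,M/U)|.
\end{equation}
Taking $M$ simple shows that the number of generators of $Y_K$ is bounded in probability.

Next let $T$ be a $\Lambda'$-lattice spanning an irreducible $V$, and take $M=p^{-n}T/T$. The coboundaries in $V/T$ form a divisible group of corank $\dim V$, so $|\Hom(Y_K,M)|=|M|\,|\Sha_K(T)[p^n]|$. On the other hand $|\Hom(Y_0,M/U)|\leq|Z^1(G,M/U)|\ll|M/U|$, uniformly in $n$ and $U$. There are finitely many lattices in $V$ up to scaling, so $\sum_U|U|^{-1}$ is bounded independently of $n$. Thus \eqref{eq:hom} gives
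\[
 \limsup\E\,|\Sha_K(T)[p^n]|\ll1
\]
uniformly in $n$, and hence $\limsup\Pr(|\Sha_K(T)|\geq p^n)\ll p^{-n}$. The torsion submodule of $Y_K$ is dual to $\Ext^1(Y_K,\Hom(\Lambda',\Z_p))$, and $\Hom(\Lambda',\Z_p)$ is isogenous to a direct sum of such lattices $T$. So the exponent of this torsion submodule is also bounded in probability, as required. \qed

\subsection{Proof of Theorems \ref{thm:number} and \ref{thm:torsion}}
Put $V=\Q_p[G]$ and $T=\Z_p[G]$, so that $c_K(T)=1$. For a lattice $T'\supset T$ in $V$, let $U=T'/T$ and let $Z_K(U)$ be the group of cocycles in $Z_K(V/T)$ with values in $U$. Lemma \ref{lem:duality}, applied to $U\rtimes G\to G$, gives
\begin{equation}\label{eq:GW}
 |Z_K(U)|=|U|^{-u}\,\cT(U)\,|\Sel^*|
\end{equation}
for every $G$-extension. Sorting the cocycles by their image in $U\rtimes G$ and applying Proposition \ref{prop:moment} gives
\begin{equation}\label{eq:first}
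 \E\,|Z_K(U)|\leq(1+o(1))\,|U|^{-u}\,\cT(U)+O\Bigl(\sum_{U'\subsetneq U}\cT(U')\Bigr).
\end{equation}

For Theorem \ref{thm:torsion}, take $T'=p^{-n}T$. Then $|Z_K(U)|=p^{n(|G|-1)}|\Cl(K)[p^n]|$, and $c_K^{(n)}$ is the largest value of $\cT$ on a submodule of $U$. The lower bound follows from \eqref{eq:GW} applied to that submodule, and the upper bound follows from \eqref{eq:first}.

For Theorem \ref{thm:number}, take $T'=\Lambda$. No lattice $T\subset T''\subsetneq\Lambda$ is optimal, so by \eqref{eq:gap} the last term of \eqref{eq:first} is $o(\cT(U))$. Comparing with \eqref{eq:GW}, we find that $\Sel^*=0$ with probability $1-o(1)$. Every element of $Z_K(V/\Lambda)$ lifts locally to $V/T$, compatibly with the local conditions. When $\Sel^*=0$, Lemma \ref{lem:duality} shows that it lifts globally. So
\[
 0\to Z_K(U)\to Z_K(V/T)\to Z_K(V/\Lambda)\to0
\]
is exact, and $|Z_K(U)|=c_K(\Lambda)[\Lambda:T]^{-u}$. The induced map on coboundaries is surjective, with kernel $Z^1(G,\Lambda)/Z^1(G,T)$. Therefore $\Sha_K(T)\to\Sha_K(\Lambda)$ is surjective, with kernel of order $\fg_K^*$. This kernel is killed by $|G|$, since $U$ is. Dualising gives the first claim. The second follows from Theorem \ref{thm:main}, as $\Sha_K(\Lambda)=\Ext^1_{\Lambda'}(Y_K,\Lambda')$. \qed

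\section{Examples}\label{sec:examples}

In this section we verify Example \ref{ex:intro}, for typical profiles. Since $\Lambda^G=\Z_p|G|^{-1}\sum_gg$ and $H^1(G,\Z_p[G])=0$, we have
\begin{equation}\label{eq:denominator}
 [Z^1(G,\Lambda):Z^1(G,\Z_p[G])]=|H^1(G,\Lambda)|\,[\Lambda:\Z_p[G]]/|G|.
\end{equation}

\subsection{Abelian characters}
Let $\chi$ be a non-trivial linear character of any $p$-group $G$, and let $R=\Z_p[\chi]$. The associated irreducible $\Q_p[G]$-module $V$ is determined by its kernel. So $R$ is a direct factor of $\Lambda$ by Lemma \ref{lem:blocks}(2). A cocycle $G\to V/R$ which satisfies the local conditions for the types $(z,1)$, with $z\in\ker\chi$, vanishes on $\ker\chi$. As $H^1(G/\ker\chi,V/R)=0$, it is a coboundary. Hence $\Ext^1(Y_0,R)=0$, and the $\chi$-component of $Y_0$ is free of rank one.

The $\chi$-component of $Y$ is thus $R\oplus X$. It has $|X||\Aut X|$ automorphisms over $R$, and it satisfies $x_S=p^{-1-u}$ and $\Ext^1(R\oplus X,R)\cong X$. Since $\mu$ is multiplicative over the factors of $\Lambda'$, this gives Example \ref{ex:intro}(1).

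If $\chi$ is ramified at $v$, the Tamagawa number of $R$ at $v$ is $|R/(\chi(g)-1:g\in D_v)|$, and otherwise it is $1$. For $G=\Z/p^2\Z$ we have $|H^1(G,\Lambda)|=p^2$ and $[\Lambda:\Z_p[G]]=p^{p+1}$, which gives Example \ref{ex:intro}(2).

\subsection{The Heisenberg group}
Let $k=\Q$, let $R=\Z_3[\zeta_3]$ and put $\pi=\zeta_3-1$. The faithful representation is $V=\Q_3(\zeta_3)^3$, on which $G$ is generated by $\mathrm{diag}(1,\zeta_3,\zeta_3^2)$ and the cyclic shift. A central element $z$ acts as $\zeta_3$. The types are the commuting pairs with $\tau\neq1$, and all $\delta_t$ are equal.

\emph{The optimal lattices.} A non-central $\tau$ fixes a line, spanned by a vector $s_\tau$ which is either $\pi$ times a standard basis vector or of the form $(1,\zeta_3^a,\zeta_3^b)$. For the standard Hermitian form we have $\langle s_\tau,s_\tau\rangle=3$. If $\tau$ and $\tau'$ lie in different maximal subgroups, then $\langle s_\tau,s_{\tau'}\rangle$ has norm $3$. Let $e_\tau$ be the orthogonal projection onto $s_\tau$.

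For a lattice $T\subset V$, let $l_\tau$ be the length of $H^1(\langle\tau\rangle,T)$, which is the torsion submodule of $T/(\tau-1)T$. Let $d_\tau\leq l_\tau$ be the dimension of its $\pi$-torsion. Both depend only on the maximal subgroup containing $\tau$. One finds
\[
 \log_3c_t(T)=\begin{cases}
 l_\tau,&\tau\text{ non-central},\ \phi\in\langle\tau\rangle,\\
 d_\tau,&\tau\text{ non-central},\ \phi\notin\langle\tau\rangle,\\
 1+d_\phi,&\tau\text{ central},\ \phi\text{ non-central},\\
 3,&\tau,\phi\text{ central}.
 \end{cases}
\]
The adjugate of $\tau-1$ is $3e_\tau$, so $2-l_\tau$ is the least $j$ with $\pi^je_\tau T\subset T$. For different maximal subgroups we have $\mathrm{tr}(e_\tau e_{\tau'})=1/3$, whence $l_\tau+l_{\tau'}\leq2$. So the sum of $l_\tau$ over the four maximal subgroups is at most $4$, with equality if and only if $T$ is stable under every $\pi e_\tau$. In that case $d_\tau=l_\tau=1$. By (a), such lattices are exactly the optimal ones, provided that they exist.

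The $s_\tau$ span $T_0=\{f\in R^3:f_1\equiv f_2\equiv f_3\bmod\pi\}$. This has index $3$ in
\[
 T_1=\{f:\langle f,s_\tau\rangle\in\pi R\text{ for all }\tau\}=\{f\in R^3:f_1+f_2+f_3\in\pi R\}.
\]
As $\pi e_\tau T_1\subset T_0$, both lattices are optimal. Conversely, scale an optimal $T$ so that $T\subset T_1$ and $T\not\subset\pi T_1$. Applying the $\pi e_\tau$ shows that $T$ contains one $s_\tau$, and then all of them. So the optimal lattices are the $\pi^nT_0$ and the $\pi^nT_1$.

The faithful factor $\Lambda_f$ of $\Lambda$ therefore has simple modules $S_1=T_1/T_0$ and $S_2=T_0/\pi T_1$, of dimensions $1$ and $2$. For $\tau$ non-central, the second projection of $Z_{(\tau,1)}(S_2)$ is the line spanned by $s_\tau$, so $\End S_2=\F_3$. Hence $\Lambda_f$ contains three non-zero orthogonal idempotents, and is the intersection of the endomorphism rings of its lattices in $V$. So $\Lambda_f=\End_R(T_0)\cap\End_R(T_1)$. This is a hereditary order of index $9$ in $M_3(R)$, isomorphic as a module to $T_1\oplus T_0^2$.

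\emph{The module $Y_0$.} Let $T$ be $T_0$ or $T_1$, and let $c:G\to V/T$ be a cocycle satisfying all the local conditions. After subtracting a coboundary we have $c(z)=0$. Then $c$ is a cocycle on $\bar G=G/\langle z\rangle$ with values in $\pi^{-1}T/T\cong T/\pi T$, and the type $(z,g)$ forces $c(g)\in(g-1)(T/\pi T)$.

The group $G$ acts trivially on $S_1$ and $S_2$, and $g-1$ has rank one on $T/\pi T$ for every non-central $g$. So $(g,f)\mapsto(g-1)f$ induces a perfect pairing $\bar G\times S_2\to S_1$ and an isomorphism $\bar G\otimes S_1\to S_2$. For $T=T_0$, the cocycle $c$ is a homomorphism $\bar G\to S_1$, and hence a coboundary. For $T=T_1$, it is a linear map $\bar G\to S_2\cong\bar G$ preserving every line, so it is a scalar and again a coboundary.

Thus the faithful component of $Y_0$ is torsion-free, and so projective. The same pairings give $\Hom(Y_0,T_0)=T_1$ and $\Hom(Y_0,T_1)=\pi^{-1}T_0$. Therefore $|\Hom(Y_0,S_1)|=9$ and $|\Hom(Y_0,S_2)|=3$. As $\Lambda'$ is hereditary, $\Ext^1(Y_K,\Lambda')$ vanishes if and only if $Y_K=Y_0$. Including the four linear components, Theorem \ref{thm:main} shows that this has density
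\[
 \prod_{i\geq3}(1-3^{-i})\prod_{i\geq2}(1-3^{-i})^5=\tfrac98\prod_{i\geq2}(1-3^{-i})^6.
\]

\emph{The higher genus number.} The formulae above give $c_t(\Lambda)=3^9$ if $\tau$ and $\phi$ are central, and $c_t(\Lambda)=3^6$ otherwise. We have $|H^1(G,T_0)|=3$ and $|H^1(G,T_1)|=9$, so $|H^1(G,\Lambda)|=3^8$. With respect to the regular trace, $\Z_3[G]$ has discriminant $3^{81}$ and a maximal order has discriminant $3^{31}$. Hence $[\Lambda:\Z_3[G]]=3^{25-2}$. By \eqref{eq:denominator} we obtain $\fg_K^*=3^{6\omega+3\omega'-28}$, which completes Example \ref{ex:intro}(3).

\section{Other primes and generalisations}

We close with the cases that our theorems leave open. If $\mu_p\subset k$, and in particular if $p=2$, then Lemma \ref{lem:duality}(1) can fail, and reciprocity imposes a relation between the Frobenius elements. One should then expect correction factors like those which roots of unity cause at good primes. If ramification above $p$ is allowed, the Frobenius elements become entangled with the cyclotomic $\Z_p$-extension, as in the counting problems of \cite{KP23}. For example, when $k=\Q$ and $G=\Z/p^2\Z$, every prime $v\neq p$ which ramifies in the subfield of degree $p$ splits in the first layer of that extension. We have not treated either situation.

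On the other hand, the genus order makes sense for every finite group $G$, and the proof of Lemma \ref{lem:order} is unchanged. If $p\nmid|G|$, then every lattice is optimal, so $\Lambda_K=\Z_p[G]$ and $\fg_K^*=1$. In that case $Y_0\cong\Lambda'$ and $Y_K\cong\Lambda'\oplus\Cl(K)[p^\infty]$. The measure $\mu$ then gives $X$ a weight proportional to $|X|^{-u-1}|\Aut X|^{-1}$, which is the prediction of Cohen and Martinet for extensions split at all infinite places. This suggests asking whether, for general $G$, the Cohen--Lenstra--Martinet heuristics extend to the odd primes dividing $|G|$ on replacing the group ring by the genus order.

\begin{thebibliography}{SmiII}

\bibitem[BK90]{BK90} S. Bloch, K. Kato, $L$-functions and Tamagawa numbers of motives. \emph{The Grothendieck Festschrift, Vol.~I}, 333--400, Birkh\"auser, 1990.

\bibitem[BE11]{BE11} N. Boston, J. S. Ellenberg, Random pro-$p$ groups, braid groups, and random tame Galois groups. \emph{Groups Geom. Dyn.} \textbf{5} (2011), 265--280.

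\bibitem[CL84]{CL84} H. Cohen, H. W. Lenstra, Jr., Heuristics on class groups of number fields. \emph{Lecture Notes in Math.} \textbf{1068}, 33--62, Springer, 1984.

\bibitem[CM90]{CM90} H. Cohen, J. Martinet, \'Etude heuristique des groupes de classes des corps de nombres. \emph{J. reine angew. Math.} \textbf{404} (1990), 39--76.

\bibitem[FLN23]{FLN23} C. Frei, D. Loughran, R. Newton, Distribution of genus numbers of abelian number fields. \emph{J. London Math. Soc.} \textbf{107} (2023).

\bibitem[Fur67]{Fur67} Y. Furuta, The genus field and genus number in algebraic number fields. \emph{Nagoya Math. J.} \textbf{29} (1967), 281--285.

\bibitem[Ger87]{Ger87} F. Gerth III, Extension of conjectures of Cohen and Lenstra. \emph{Exposition. Math.} \textbf{5} (1987), 181--184.

\bibitem[GT12]{GT12} B. Green, T. Tao, The quantitative behaviour of polynomial orbits on nilmanifolds. \emph{Ann. of Math.} \textbf{175} (2012), 465--540.

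\bibitem[Koc02]{Koc02} H. Koch, \emph{Galois theory of $p$-extensions}. Springer, 2002.

\bibitem[KL25]{KL25} P. Koymans, Y. Liu, Statistics of bad parts of class groups. arXiv:2512.22849.

\bibitem[KP22]{KP22} P. Koymans, C. Pagano, On the distribution of $\mathrm{Cl}(K)[l^\infty]$ for degree $l$ cyclic fields. \emph{J. Eur. Math. Soc.} \textbf{24} (2022), 1189--1283.

\bibitem[KP23]{KP23} P. Koymans, C. Pagano, Malle's conjecture for fair counting functions. arXiv:2309.04838.

\bibitem[KS26]{KS26} P. Koymans, A. Smith, Tamagawa ratios and unbounded Selmer moments. arXiv:2606.31649.

\bibitem[LO77]{LO77} J. C. Lagarias, A. M. Odlyzko, Effective versions of the Chebotarev density theorem. \emph{Algebraic number fields (Durham, 1975)}, 409--464, Academic Press, 1977.

\bibitem[LOS24]{LOS24} R. J. Lemke Oliver, A. Smith, Faithful Artin induction and the Chebotarev density theorem. arXiv:2405.08383.

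\bibitem[Liu24]{Liu24} Y. Liu, On the distribution of class groups of abelian extensions. arXiv:2411.19318.

\bibitem[NSW08]{NSW08} J. Neukirch, A. Schmidt, K. Wingberg, \emph{Cohomology of number fields}. Second edition, Springer, 2008.

\bibitem[SW22]{SW22} W. Sawin, M. M. Wood, The moment problem for random objects in a category. arXiv:2210.06279.

\bibitem[SmiI]{SmiI} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I. arXiv:2207.05674.

\bibitem[SmiII]{SmiII} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families II. arXiv:2207.05143.

\bibitem[Sta74]{Sta74} H. M. Stark, Some effective cases of the Brauer--Siegel theorem. \emph{Invent. Math.} \textbf{23} (1974), 135--152.

\bibitem[Ten15]{Ten15} G. Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}. Third edition, American Mathematical Society, 2015.

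\end{thebibliography}
\end{document}
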